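# The cost of computing scattering resonances

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how much information about a compactly supported potential is needed to compute its scattering resonances. In odd dimensions $d\ge3$, the resonances in a disc of radius $r$ can be computed with guaranteed accuracy $\varepsilon$ from $(1/\varepsilon)^{r^{d+o(1)}}$ values of the potential, and no algorithm can do with fewer. The lower bound already holds for real smooth potentials. It rests on a construction of such potentials whose resolvents have poles of order $r^{d-o(1)}$. The same construction shows that the exponent $d$ in the classical bound on the resolvent away from resonances is attained by generic smooth potentials.

## 1. Introduction and Main Results

This paper is concerned with the following question:

> *Can the resonances of a Schrödinger operator be computed with a guaranteed error, and what is the least possible cost of doing so?*

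Ben-Artzi, Marletta and Rösler [3] showed that a single sequence of algorithms converges to the resonances of every compactly supported $\mathcal C^1$ potential. Their result does not say at which stage every output point is close to a resonance. We give an algorithm with two-sided error control, and we prove that its cost is optimal up to logarithmic factors in the exponent. Most of the work goes into the lower bound, which is a statement about resonances themselves.

### 1.1. Quantum Resonances

Throughout, $d\ge3$ is odd. Let $Q$ be the closed cube of edge length $M$ centered at the origin, and let $q$ be bounded and supported in $Q$. The free resolvent $R_0(z)=(-\Delta-z^2)^{-1}$, restricted to $L^2(Q)$, continues from $\operatorname{Im}z>0$ to an entire family of compact operators. Put
$$K_q(z)=qR_0(z),\qquad R_q(z)=R_0(z)(I+K_q(z))^{-1}.$$
Thus $R_q$ is the meromorphic continuation of the cut-off resolvent of $-\Delta+q$.

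**Definition 1.1** (Resonance). A *resonance* of $q$ is a pole of $(I+K_q(z))^{-1}$. The set of resonances, repeated according to multiplicity (see Section 2), is denoted $\operatorname{Res}(q)$.

Zworski [25] proved that there are $O(r^d)$ resonances in $|z|\le r$. The order $d$ is attained generically [8, 10], and generic resonances are simple [19]. The determinant estimates behind the upper bound also show that $\|R_q(z)\|\le\exp(|z|^{d+o(1)})$ away from resonances. Estimates of this type underlie, for instance, the passage from quasimodes to resonances [23]; see [14] for a general account.

These bounds allow resonances to be extremely unstable, but the known mechanisms of instability are much weaker. Pseudospectral quasimodes [11] give growth that is exponential in the first power of the frequency. A different, semiclassical, instability was found in [6]. We are not aware of an earlier example that approaches the exponent $d$.

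### 1.2. Algorithms and Their Cost

We use the framework of the Solvability Complexity Index [2, 17]. Fix an integer $s\ge1$ and $A>0$, and let
$$\Omega=\{q\in\mathcal C^s(\mathbb R^d;\mathbb C):\ \operatorname{supp}q\subset Q,\ \|q\|_{\mathcal C^s}\le A\}.$$
An *algorithm* reads finitely many values $q(x)$, at points that may depend on the values already read, and returns an output determined by these values. It is *arithmetic* if it performs only finitely many arithmetic operations and comparisons. Information that does not depend on $q$, such as the Green's function values used in [3], is free in our lower bounds.

**Definition 1.2** (Cost). A finite list $Z\subset\mathbb C$ is an *$(r,\varepsilon)$-approximation* of $\operatorname{Res}(q)$ if its points can be matched one-to-one with resonances at distance at most $\varepsilon$, so that every resonance in $|z|\le r$ is matched with its full multiplicity. The *cost* $\mathcal N(r,\varepsilon)$ is the least $P$ for which some algorithm returns an $(r,\varepsilon)$-approximation for every $q\in\Omega$ after reading at most $P$ values.

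The journal version of [3] dispenses with knowledge of the support and, under a priori bounds, obtains one-sided error control. Obstacles are treated in [4], error control for spectra in [9], and verified enclosures of particular resonances in [5]. None of these works gives a lower bound on the cost of computing resonances.

### 1.3. Main Results

In the next two theorems $c,C,r_0>0$ depend only on $d,s,M,A$.

**Theorem 1.3.** *For all $r\ge r_0$ and $0<\varepsilon\le\frac14$,*
$$c\Big(\frac r{\log r}\Big)^d\log\frac1\varepsilon\ \le\ \log\mathcal N(r,\varepsilon)\ \le\ C\,r^d\log\frac r\varepsilon .$$
*The upper bound is achieved by an arithmetic algorithm whose total number of operations obeys the same bound. The lower bound remains true if only real smooth potentials are admitted and multiplicities are ignored.*

**Theorem 1.4.** *For every $r\ge r_0$ there is a real smooth $q\in\Omega$ with $\|q\|_{\mathcal C^s}\le e^{-cr}$ such that $R_q$ has a pole of order at least $c(r/\log r)^d$ in $|z|\le r$.*

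By [25], the order of a pole in this disc is $O(r^d)$. The next theorem shows that the phenomenon is not confined to specially chosen small potentials.

**Theorem 1.5.** *Let $\mathcal X$ be the Fréchet space of real smooth functions supported in $Q$. For all $q$ in a dense $G_\delta$ subset of $\mathcal X$ there are points $z_j$ with $|z_j|\to\infty$ and*
$$\operatorname{dist}(z_j,\operatorname{Res}(q))\ge\tfrac14,\qquad \|R_q(z_j)\|\ge\exp\big(|z_j|^{d-1/j}\big).$$

**Remark 1.6.**

(i) Every $q\in\mathcal X$ satisfies $\|R_q(z)\|\le\exp(C_q|z|^d\log|z|)$ when $|z|\ge2$ and $\operatorname{dist}(z,\operatorname{Res}(q))\ge\frac14$. This follows from Lemma 4.1 and the maximum principle. Hence the exponent in Theorem 1.5 is optimal.

(ii) If $\operatorname{Res}(q)\neq\emptyset$, Theorem 1.3 also gives error control in the Attouch–Wets metric used in [3]. One increases $r$ until a resonance is found. Its position bounds the radius needed to compute $\operatorname{dist}(\cdot,\operatorname{Res}(q))$ on any given disc. Nonzero real potentials always have a resonance [22], while complex ones need not [7].

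(iii) We do not close the logarithmic gap in Theorem 1.3, and we do not treat even dimensions. The poles we construct lie far below the real axis.

The lower bounds are proved in three steps. First we find a symmetric matrix polynomial whose determinant has a zero of very high order, which can be restored after any small perturbation. Then we realize this matrix as the reflection of waves between an array of small bumps and an oscillating potential. Finally we perturb one bump in a way that a given algorithm does not see.

The first step is a form of pole placement from control theory [24]. The second uses the fact that rapidly oscillating potentials act at second order [12, 13]; what is new is that this effect can produce an arbitrary matrix. The third is Bakhvalov's fooling argument [1].

**Organization of the paper.** Section 2 recalls facts about analytic continuation and multiplicities. Section 3 treats the matrix model. In Section 4 we define the algorithm and prove the upper bound. The potentials are constructed in Section 5, and the lower bounds are deduced in Section 6. Appendix A contains two lemmas on fundamental solutions.

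## 2. Analytic Continuation

The operator $R_0(z)$ is convolution with
$$G(x,z)=e^{\mathrm iz|x|}\,|x|^{2-d}\,p_d(z|x|),\tag{2.1}$$
where $p_d$ is a polynomial of degree $(d-3)/2$. By analytic continuation,
$$R_0(z)(-\Delta-z^2)f=f\tag{2.2}$$
for every $z\in\mathbb C$ and every compactly supported distribution $f$.

Let $F(z)-I$ be a holomorphic family of compact operators, with $F$ invertible somewhere. The *multiplicity* of $F$ at a point is $\frac1{2\pi\mathrm i}\operatorname{tr}\oint F'F^{-1}dz$, taken over a small circle around that point. We use the following facts from [16]; see also [14, App. C].

- Multiplicities add under products.
- If $F-I$ has finite rank, the multiplicity is the order of vanishing of $\det F$.
- The order of a pole of $F^{-1}$ is at most the multiplicity.
- If $\|F^{-1}(\tilde F-F)\|<1$ on the boundary of a bounded domain, then $F$ and $\tilde F$ have the same total multiplicity inside (Rouché's theorem).

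The multiplicity of a resonance is that of $I+K_q$. It does not depend on the set to which $R_0$ is restricted, provided this set contains $\operatorname{supp}q$.

**Lemma 2.1.** *Suppose that $q_1$ has no resonance in an open set $D$, and that $q_2$ vanishes outside a bounded set $B$. Then the resonances of $q_1+q_2$ in $D$ are, with multiplicities, the points where $I+q_2R_{q_1}$ is not invertible on $L^2(B)$. At all other points of $D$ we have $R_{q_1+q_2}=R_{q_1}(I+q_2R_{q_1})^{-1}$.*

*Proof.* We have $I+K_{q_1+q_2}=(I+q_2R_{q_1})(I+K_{q_1})$. The first factor is block triangular, because $q_2R_{q_1}$ maps into $L^2(B)$. ∎

## 3. Abstract Error Estimates

Let $k,N$ be positive integers, with $n=kN$ sufficiently large. Define the symmetric $N\times N$ matrix $T_0(\zeta)$ by
$$(T_0)_{ij}=\begin{cases}\zeta^k,&i+j=N+1,\\-1,&i+j=N+2,\\0,&\text{otherwise.}\end{cases}$$
Direct multiplication shows that $(T_0^{-1})_{ij}=\zeta^{-k(N+2-i-j)}$ for $i+j\le N+1$, and that the other entries vanish. Hence
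$$\det T_0=\pm\zeta^n,\qquad (T_0^{-1})_{11}=\zeta^{-n},\qquad\|T_0^{-1}\|\le N\ \text{ for }|\zeta|=1 .$$
Each $p\in\{1,\dots,n\}$ can be written uniquely as $p=k(N+1-j)-l$ with $1\le j\le N$ and $0\le l<k$. Put
$$E_p=\tfrac12\zeta^l(e_1e_j^T+e_je_1^T),\qquad T_c=T_0+\sum_{p=1}^nc_pE_p,\qquad c\in\mathcal K:=\{c\in\mathbb C^n:\max|c_p|\le n^{-6}\}.$$
Then $\operatorname{tr}(T_0^{-1}E_p)=\zeta^{-p}$, and $\|T_c-T_0\|\le n^{-5}$ for $|\zeta|\le1$.

### 3.1. Placing the Zeros

**Lemma 3.1.** *Let $X_c(\zeta)$ be an $N\times N$ matrix that is continuous on $\mathcal K\times\{|\zeta|\le1\}$, holomorphic in $\zeta$, and satisfies $\|X_c\|\le n^{-10}$. Then there is $c\in\mathcal K$ such that $\det(T_c+X_c)$ has a zero of order $n$ at $0$ and no other zero in $|\zeta|\le1$.*

*Proof.* On $|\zeta|=1$ the matrix $Y=T_0^{-1}(T_c-T_0+X_c)$ has norm at most $2n^{-4}$. Therefore $\det(T_c+X_c)=\pm\zeta^ne^{\psi}$ there, with
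$$\psi=\operatorname{tr}\log(I+Y)=\sum_{p=1}^nc_p\zeta^{-p}+O(n^{-7}).$$
In particular the determinant has exactly $n$ zeros $\zeta_1,\dots,\zeta_n$ in the disc.

Let $\Psi_p(c)$ be the Fourier coefficient of $\zeta^{-p}$ in $\psi$. Factoring out the zeros gives $\Psi_p(c)=-\frac1p\sum_j\zeta_j^p$. The continuous map $c\mapsto c-(\Psi_p(c))_{p=1}^n$ sends $\mathcal K$ into itself, so it has a fixed point by Brouwer's theorem. There the first $n$ power sums of the $\zeta_j$ vanish, and hence all $\zeta_j$ vanish. ∎

### 3.2. Moving the Zeros

**Lemma 3.2.** *Let $c\in\mathcal K$, and let $X(\zeta,\theta)$ be holomorphic for $|\zeta|\le1$, $|\theta|\le\frac14$, with $\|X\|\le n^{-10}$. Put*
$$F(\zeta,\theta)=\det\big(T_c+\theta(T_c-I)e_1e_1^T+X\big),$$
*and suppose that $F(\cdot,0)$ vanishes to order $n$ at $0$. Then:*

(i) *$F(\zeta,\theta)\ne0$ if $\theta\neq0$ and $|\zeta|^n\le|\theta|/2$;*

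(ii) *if $0<|\zeta|\le\frac12$, then $F(\zeta,\theta)=0$ for some $\theta$ with $|\theta|<2|\zeta|^n$.*

*Proof.* The matrix
$$T_0+\theta(T_0-I)e_1e_1^T=T_0\big(I+\theta(I-T_0^{-1})e_1e_1^T\big)$$
has determinant $\pm((1+\theta)\zeta^n-\theta)$. For $|\zeta|=1$ we have $|1+\theta(1-\zeta^{-n})|\ge\frac12$, so its inverse has norm at most $2N^2$. It differs from the matrix defining $F$ by at most $2n^{-5}$. Consequently
$$\pm F=(1+\theta)\zeta^n-\theta+e(\zeta,\theta),\qquad e=O(n^{-2}),$$
first for $|\zeta|=1$ and then, by the maximum principle, for $|\zeta|\le1$.

Apply the Schwarz lemma to $e(\zeta,0)$ in $\zeta$, and to $e(\zeta,\theta)-e(\zeta,0)$ in $\theta$. This gives $|e|\le\frac1{10}(|\zeta|^n+|\theta|)$. Thus $|(1+\theta)\zeta^n+e|<|\theta|$ whenever $\theta\ne0$ and $|\zeta|^n\le|\theta|/2$. This proves (i), and (ii) follows from Rouché's theorem on the circle $|\theta|=2|\zeta|^n$. ∎

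## 4. Definition of the Algorithm

In this section constants depend only on $d,M,A$, and we write $K=K_q$.

### 4.1. Error Estimates

The singular values of the free resolvent on $L^2(Q)$ satisfy
$$s_j(R_0(z))\le C\exp\big(C|z|-j^{1/(d-1)}/C\big)+Cj^{-1/d},\tag{4.1}$$
and the first term may be omitted for $\operatorname{Im}z\ge0$; see [14, §3.4]. Also $\|R_0(z)\|\le1/\operatorname{dist}(z^2,[0,\infty))$ for $\operatorname{Im}z>0$. We can therefore fix $\mu_0>1$ such that, for all $q\in\Omega$,
$$|\det(I-K(\mathrm i\mu_0)^{d+1})|\ge\tfrac12,\qquad\|K(z)\|\le\tfrac14\ \text{ for }|z-\mathrm i\mu_0|\le1 .$$
The next lemma is the classical resolvent bound, in the uniform version that we need.

**Lemma 4.1.** *Let $q\in\Omega$, $R\ge\mu_0+1$ and $0<\eta<1$. There are finitely many open discs, with radii summing to at most $\eta$, outside which*
$$\|(I+K(z))^{-1}\|\le(R/\eta)^{CR^d},\qquad|z|\le R.$$

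*Proof.* By (4.1), $\prod_j(1+s_j(K(z)^{d+1}))\le e^{CR^d}$ for $|z|\le20R$. The same bound holds for the entire function $D(z)=\det(I-K(z)^{d+1})$.

Cartan's estimate [20, §11.3] states the following. If $f$ is holomorphic in $|w|\le2eR'$ with $|f(0)|=1$, then $\log|f|\ge-\log(15e^3/\eta')\log\max|f|$ in $|w|\le R'$, outside discs whose radii sum to at most $\eta'R'$. Applied to $D(\mathrm i\mu_0+w)/D(\mathrm i\mu_0)$ with $R'=2R$, it gives $|D|\ge(R/\eta)^{-CR^d}$ outside the required discs.

Now use the inequality $\|(I+B)^{-1}\|\le\prod_j(1+s_j(B))/|\det(I+B)|$ from [15, Th. V.5.1], together with
$$(I+K)^{-1}=(I-K+\dots-K^d)(I-K^{d+1})^{-1}.\qquad∎$$

Divide $Q$ into cubes of edge length $h$ with centers $x_i$. Let $\tilde G(x,z)$ be the Taylor polynomial of $G(x,z)$ in $z$ of degree $\lceil\log_2(1/h)\rceil$. At the points $x=x_i-x_j$, round its coefficients to Gaussian rationals, changing its values on $|z|\le R$ by at most $h$. Let $\tilde K(z)$ be the operator whose kernel on the product of the $i$-th and $j$-th cubes is $q(x_i)\tilde G(x_i-x_j,z)$ for $i\ne j$, and $0$ for $i=j$. Then
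$$\|K(z)-\tilde K(z)\|\le e^{CR}h,\qquad|z|\le R.\tag{4.2}$$
Indeed, (2.1) gives $|G|\le e^{CR}|x|^{2-d}$ and $|\nabla G|\le e^{CR}|x|^{1-d}$, and Cauchy's estimate gives $|G-\tilde G|\le e^{CR}h|x|^{2-d}$. In Schur's test, pairs of cubes at distance $O(h)$ contribute $e^{CR}h^2$, and the others contribute $e^{CR}h$.

### 4.2. The Algorithm

Given $r\ge2$ and $\varepsilon\le\frac14$, put $R=r+\mu_0+3$ and $\eta=\varepsilon/4$. Choose $h$ so that the product of the bounds in Lemma 4.1 and (4.2) is at most $\frac14$. This is possible with $1/h\le(r/\varepsilon)^{Cr^d}$. The algorithm has three steps.

1. Read the values $q(x_i)$, and compute the coefficients of the polynomial $f(z)=\det(I+\tilde K(z))$ by Gaussian elimination and interpolation.
2. The polynomial $f$ has no root in $|z-\mathrm i\mu_0|\le1$, so the roots of $w^{\deg f}f(\mathrm i\mu_0+1/w)$ lie in the unit disc. Approximate them, with multiplicities, to accuracy $\varepsilon/(4R^2)$.
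3. For each nonzero approximate root $w$, output $\mathrm i\mu_0+1/w$ if its modulus is at most $r+\varepsilon$.

By [21], the roots of a polynomial that all lie in the unit disc can be approximated with a number of operations polynomial in the degree and in the logarithm of the inverse accuracy. So the whole procedure takes $(1/h)^C$ operations.

*Proof of the upper bound in Theorem 1.3.* Each connected component of the union of the discs in Lemma 4.1 has diameter at most $\varepsilon/2$. Outside these discs, and within $|z|\le R$, we have $\|(I+K)^{-1}(\tilde K-K)\|\le\frac14$. So there are neither resonances nor roots of $f$ there. By Rouché's theorem, each component that meets $|z|\le r+2$ contains equally many resonances and roots of $f$. Match them within each component. Step 2 moves each relevant root by at most $\varepsilon/2$, so the output is an $(r,\varepsilon)$-approximation. ∎

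## 5. Construction of the Potentials

Write $B(\rho)$ for the open ball of radius $\rho$ centered at the origin. In this section $R_0$ is restricted to a ball containing $B(2)$ and all supports. We add a potential to a real, compactly supported background $q_0$ that vanishes on $B(2)$. There are two cases, each with a large parameter $L$:

- **(a)** $q_0=0$ and $k=\lfloor\kappa L/\log L\rfloor$, where $\kappa=\kappa(d,s)>0$ is small;
- **(b)** $q_0$ is in the Gevrey class of order $1+\delta/4$ and $k=\lfloor L^{1-\delta}\rfloor$, where $0<\delta<\frac13$.

Put $N=k^{d-1}$, $n=k^d$ and $H=L^k$.

**Proposition 5.1.** *Fix $C_1>0$ and let $L$ be large. There are a point $z_0$ with $L\le|z_0|\le2L$, a real $V\in\mathcal C_c^\infty(B(2))$ with $\|V\|_{\mathcal C^s}\le H^{-1}$, and a ball $B_1\subset B(2)$ of radius $h\le H^{-1}$, such that $q=q_0+V$ has the following properties.*

(i) *The only resonance in $|z-z_0|\le1$ is $z_0$, and it has multiplicity $n$.*

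(ii) *$\|R_q(z)\|_{L^2(B(2))\to L^2(B(2))}\ge\frac12|z-z_0|^{-n}$ for $0<|z-z_0|\le\frac12$.*

(iii) *Let $p$ be supported in $B_1$, with $\int p=1$ and $|p|\le C_1h^{-d}$, and let $0<\theta\le\frac14$. Then $q+\theta h^{d+s+1}p$ has no resonance with $|z-z_0|^n\le\theta/2$.*

### 5.1. Parameters

Choose first a large constant $b=b(d)$, and put
$$a=\tfrac12\big(4(d+s+1)+5\big)b,\qquad\rho=1/a.$$
Then choose $\kappa$ small depending on $a$, and finally $L$ large. In both cases $\frac12L^{2/3}\le k\le\kappa L/\log L$. Put
$$\sigma=a\log H,\qquad z_0=L-\mathrm i\sigma,\qquad z=z_0+\zeta .$$
We take $\kappa$ so small that $\sigma\le L/2$. Unless stated otherwise, $|\zeta|\le1$.

In Sections 5.1 and 5.2, **constants $C$ depend only on $d$**. Every factor $L^{O(1)}$ or $e^{O(k)}$ is at most $H$ once $L$ is large, whatever the implied constant. Note also that $e^{\rho\sigma}=H$.

Let $e=(0,\dots,0,1)$. Let $y_1,\dots,y_N$ be the points of the unit sphere near $e$ whose first $d-1$ coordinates form the grid $L^{-2}\{1,\dots,k\}^{d-1}$. They lie within $1/L$ of $e$. Put
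$$u_y(x)=G(x-y,z),\qquad u_j=u_{y_j},\qquad\langle f,f'\rangle=\int ff'\,dx .$$
The pairing is bilinear, and $R_0=R_0(z)$ is symmetric with respect to it. For $|y-e|\le2/L$, formula (2.1) and Cauchy's estimate on polydiscs of radius $1/L$ give
$$\sup_{B(\rho)}|\partial^\alpha u_y|\le e^\sigma H^CL^{2|\alpha|}\quad(|\alpha|\le L),\qquad\int_{B(2\rho)}|G|\,dx\le H^C.\tag{5.1}$$

Let $m=\lfloor c_0\rho L\rfloor$, with a small $c_0=c_0(d)$. By [18, Th. 1.4.2] there is $g\in\mathcal C_c^\infty(B(\rho))$ with $0\le g\le1$, $g=1$ on $B(\rho/2)$, and
$$|\partial^\alpha g|\le(Cc_0L)^{|\alpha|}\le L^{|\alpha|}\qquad(|\alpha|\le m).\tag{5.2}$$
Since $k=o(L)$, all orders of differentiation that are $O(k)$ are covered by (5.1) and (5.2).

We often integrate by parts in the following form. If $f\in\mathcal C_c^\infty(B(\rho))$ satisfies $|\partial^\alpha f|\le\Gamma L^{6|\alpha|}$ for $|\alpha|\le j$, then
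$$\Big|\int e^{\mathrm i\xi\cdot x}f\,dx\Big|\le\Gamma L^{-j}\qquad\text{for }|\xi|\ge L^9.\tag{5.3}$$

### 5.2. Realizing a Matrix

Call $S(\zeta)$ *admissible* if it is a symmetric $N\times N$ matrix polynomial of degree at most $k$ whose coefficients have entries of modulus at most $3$.

**Lemma 5.2.** *There is a real $W\in\mathcal C_c^\infty(B(\rho))$, and for each admissible $S$ a real $U\in\mathcal C_c^\infty(B(\rho))$ depending real-linearly on $S$, such that $\|W\|_{\mathcal C^s},\|U\|_{\mathcal C^s}\le H^C$ and, for all $i,j$,*
$$|\langle Wu_i,u_j\rangle|+|\langle Uu_i,u_j\rangle|+|\langle Wu_i,R_0Wu_j\rangle|\le e^{2\sigma}H^{-a},\tag{5.4}$$
$$\big|\langle Uu_i,R_0Wu_j\rangle+\langle Wu_i,R_0Uu_j\rangle-e^{2\sigma}S_{ij}(\zeta)\big|\le e^{2\sigma}H^{-2}.\tag{5.5}$$

*Proof.* **I. Separating the waves $u_j$.** Take the tensor product Lagrange polynomial for the grid that equals $1$ at $y_j$ and $0$ at the other $y_i$. It has degree at most $(d-1)k$ and is bounded by $H^C$ on the unit sphere. On the sphere, write it as $\sum_{l\le(d-1)k}Y_{j,l}$, with $Y_{j,l}$ harmonic and homogeneous of degree $l$. By orthogonality and the derivative estimates for harmonic functions, the coefficients of $Y_{j,l}$ are at most $H^C$.

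With $\eta_l$ from Lemma A.1, put $f_j=e^\sigma\sum_l\eta_l(z)^{-1}Y_{j,l}(\partial)$. That lemma gives $(f_ju_i)(0)=e^\sigma\delta_{ij}$. It also shows that the coefficients of $f_j$ are holomorphic and bounded by $H^C$ on the larger disc $|\zeta|\le k$. Thus the form
$$\sum_{i,j}S_{ij}(\zeta)\,(f_iu)(0)\,(f_jv)(0)=\sum_{\alpha,\alpha'}F_{\alpha\alpha'}(z)\,\partial^\alpha u(0)\,\partial^{\alpha'}v(0)\tag{5.6}$$
takes the value $e^{2\sigma}S_{ij}$ at $(u,v)=(u_i,u_j)$, and $|F_{\alpha\alpha'}|\le H^C$ for $|\zeta|\le k$.

**II. Passing to real constant coefficients.** Let $F$ be one of the $F_{\alpha\alpha'}$, let $\lambda_0=z_0^2$, and put $\omega(\lambda)=(\lambda-\lambda_0)(\lambda-\bar\lambda_0)$. Define $\tilde F(\lambda)=F(\sqrt\lambda)$ on $|\lambda-\lambda_0|\le kL$, where $|\sqrt\lambda-z_0|\le k$. Extend it to the conjugate disc by $\tilde F(\bar\lambda)=\overline{\tilde F(\lambda)}$. The two discs are disjoint, since their centers are $4L\sigma$ apart.

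The polynomial $\Pi$ of degree less than $2J_1$ that interpolates $\tilde F$ to order $J_1$ at $\lambda_0$ and $\bar\lambda_0$ is real. Hermite's formula, with the integral taken over the two boundary circles, reads
$$\Pi(\lambda')=\frac1{2\pi\mathrm i}\oint\frac{\omega(\lambda)^{J_1}-\omega(\lambda')^{J_1}}{(\lambda-\lambda')\,\omega(\lambda)^{J_1}}\,\tilde F(\lambda)\,d\lambda .$$
So the coefficients of $\Pi$ are at most $H^CL^{CJ_1}$. For $|\zeta|\le1$ we have $|z^2-\lambda_0|\le3L$, and hence $|\omega(z^2)/\omega(\lambda)|\le6/k\le L^{-1/2}$ on the circles. It follows that $|F(z)-\Pi(z^2)|\le H^CL^{-J_1/2}$.

Take $J_1$ to be a large multiple of $k$, depending only on $d$, and replace each $F_{\alpha\alpha'}(z)$ in (5.6) by its polynomial $\Pi(z^2)$. On solutions of the Helmholtz equation, $\Pi(z^2)u=\Pi(-\Delta)u$. Next use the identity
$$f\,\partial^{\alpha'}v=\sum_{\gamma\le\alpha'}(-1)^{|\alpha'-\gamma|}\binom{\alpha'}{\gamma}\partial^\gamma(v\,\partial^{\alpha'-\gamma}f).$$
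We obtain a constant $\nu=\nu(d)$ and real numbers $A_{\alpha\gamma}$, which are independent of $z$, real-linear in $S$ and bounded by $H^C$, such that
$$\sum_{|\alpha|,|\gamma|\le\nu k}A_{\alpha\gamma}\,\partial^\gamma(u_j\partial^\alpha u_i)(0)=e^{2\sigma}\big(S_{ij}+O(H^{-3})\big).\tag{5.7}$$

**III. Smoothing the point evaluation.** Let $g_\epsilon=\epsilon^{-d}g(\cdot/\epsilon)/\int g$, and put
$$\varphi=\sum_{j=1}^{J_2}(-1)^{j-1}\binom{J_2}{j}g_{jL^{-4}},$$
where $J_2=O(k)$. This function is supported in $B(L^{-3})$. It satisfies $\|\varphi\|_{L^1}\le2^{J_2}$, and $|\partial^\alpha\varphi|\le HL^{5|\alpha|}$ for $|\alpha|\le m$. Moreover $\int\varphi f=f(0)$ for every polynomial $f$ of degree less than $J_2$.

By Taylor's formula and (5.1), replacing evaluation at $0$ in (5.7) by integration against $\varphi$ causes an error of at most $e^{2\sigma}H^CL^{-J_2}$. Take $J_2$ to be a large multiple of $k$, and put $\varphi_\alpha=\sum_\gamma A_{\alpha\gamma}(-\partial)^\gamma\varphi$. Then
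$$\sum_{|\alpha|\le\nu k}\int\varphi_\alpha\,u_j\,\partial^\alpha u_i\,dx=e^{2\sigma}\big(S_{ij}+O(H^{-3})\big).\tag{5.8}$$

**IV. Definition of $W$ and $U$.** Let $J>\nu k$ be a multiple of $k$, to be fixed in Step V. The exponents $C$ below do not depend on $J/k$. Put
$$\xi_\ell=L^{12}\frac{\ell}{|\ell|^2}\quad(\ell\in\{1,\dots,J\}^d),\qquad\Xi=\{\pm\xi_\ell\}.$$
Since $|\xi_\ell-\xi_{\ell'}|=L^{12}|\ell-\ell'|/(|\ell||\ell'|)$, distinct points of $\Xi\cup\{0\}$ are at least $L^9$ apart. For $\xi\in\Xi$ define
$$D_\xi=\frac1{|\xi|^2}\sum_{j<J}\Big(\frac{2\mathrm i\,\xi\cdot\nabla}{|\xi|^2}\Big)^j.$$
We have $\xi_\ell/|\xi_\ell|^2=L^{-12}\ell$, and so
$$|\xi_\ell|^2D_{\xi_\ell}=\sum_{|\alpha|<J}(2\mathrm iL^{-12})^{|\alpha|}\frac{|\alpha|!}{\alpha!}\,\ell^\alpha\partial^\alpha .$$
This is a polynomial in $\ell$ of degree less than $J$. Its coefficients are recovered exactly by Lagrange interpolation on $\{1,\dots,J\}^d$, and the Lagrange polynomials of this grid have coefficients $e^{O(J)}$. Hence
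$$\partial^\alpha=\sum_\ell c_{\alpha\ell}D_{\xi_\ell}=\sum_\ell\bar c_{\alpha\ell}D_{-\xi_\ell},\qquad|c_{\alpha\ell}|\le H^C\qquad(|\alpha|\le\nu k),$$
where the second identity is the complex conjugate of the first.

Put $w_{\xi_\ell}=\frac14\sum_\alpha c_{\alpha\ell}\varphi_\alpha$ and $w_{-\xi_\ell}=\overline{w_{\xi_\ell}}$. Then
$$\sum_{\xi\in\Xi}w_\xi D_\xi=\frac12\sum_\alpha\varphi_\alpha\partial^\alpha,\qquad|\partial^\gamma w_\xi|\le H^CL^{5|\gamma|}\quad(|\gamma|\le m/2).\tag{5.9}$$
Define
$$W=g\sum_{\xi\in\Xi}e^{\mathrm i\xi\cdot x},\qquad U=\sum_{\xi\in\Xi}w_\xi\,e^{-\mathrm i\xi\cdot x}.$$
Both functions are real, and their $\mathcal C^s$ norms are at most $H^C$.

**V. Proof of (5.5).** Let $u=u_j$. Since $u$ solves the Helmholtz equation in $B(\rho)$,
$$(-\Delta-z^2)\big(ge^{\mathrm i\xi\cdot x}D_\xi u\big)=ge^{\mathrm i\xi\cdot x}u-ge^{\mathrm i\xi\cdot x}\Big(\frac{2\mathrm i\,\xi\cdot\nabla}{|\xi|^2}\Big)^Ju-e^{\mathrm i\xi\cdot x}\big(2\nabla g\cdot(\mathrm i\xi+\nabla)+\Delta g\big)D_\xi u .$$
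Apply $R_0$, use (2.2), and evaluate on $B(L^{-3})$.

The second term on the right is $O(e^\sigma H^CL^{-J})$ by (5.1), because $|\xi|\ge L^{11}$. The third term is supported in $|x|\ge\rho/2$. At the relevant distances the derivatives of $G$ are at most $H^CL^{2|\alpha|}$, so (5.3) gives the same bound for its contribution. Therefore
$$R_0(Wu_j)=\sum_{\xi\in\Xi}e^{\mathrm i\xi\cdot x}D_\xi u_j+O(e^\sigma H^CL^{-J})\qquad\text{on }B(L^{-3}).$$
Multiply by $Uu_i$ and integrate. The terms containing two different frequencies are $O(e^{2\sigma}H^CL^{-J})$ by (5.3). By (5.9), what remains is
$$\langle Uu_i,R_0Wu_j\rangle=\frac12\sum_\alpha\int\varphi_\alpha u_i\,\partial^\alpha u_j\,dx+O(e^{2\sigma}H^CL^{-J}).$$
Fix $J/k$ so large that $H^CL^{-J}\le H^{-3}$. Now (5.5) follows from (5.8) and the symmetry of $R_0$ and $S$.

**VI. Proof of (5.4).** The first two terms are handled by (5.3), with a sufficiently large multiple of $k$ integrations by parts. For the third term we show that the frequencies do not match.

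Write $u_j=e^{-\mathrm iLx_d}v_j$. For complex $x$ within $O(\rho)$ of the origin, the holomorphic extension of $|x-y_j|$ equals $1-x_d+O(\rho^2+1/L)$. So $|v_j|\le e^\sigma H^Ce^{C\rho^2L}$ there. Cauchy's estimate on polydiscs of radius $\rho$, together with (5.2), gives
$$|\partial^\alpha(gv_j)|\le e^\sigma H^Ce^{C\rho^2L}(Cc_0L)^{|\alpha|},\qquad|\alpha|\le m.$$
If $c_0$ is small, Plancherel's theorem with $m$ derivatives yields
$$\|\widehat{gv_j}\|_{L^2(|\eta|\ge L)}\le e^\sigma H^Ce^{C\rho^2L}2^{-m}\le e^\sigma H^Ce^{-c_0\rho L/4}.\tag{5.10}$$
The last step uses that $\rho$ is small, that is, $b$ is large.

Let $G_0$ be the restriction of $G$ to $B(2\rho)$, so that $|\hat G_0|\le H^C$. Then
$$\langle Wu_i,R_0Wu_j\rangle=(2\pi)^{-d}\sum_{\xi,\xi'\in\Xi}\int\hat G_0(\eta)\,\widehat{gv_i}(-\eta-\xi+Le)\,\widehat{gv_j}(\eta-\xi'+Le)\,d\eta .$$
The two arguments add up to $2Le-\xi-\xi'$. This vector has length at least $2L$, since $\xi+\xi'$ is either $0$ or of length at least $L^9$. So one of the two arguments has length at least $L$. By (5.10), (5.1) and the Cauchy–Schwarz inequality, the sum is at most $e^{2\sigma}H^Ce^{-c_0\rho L/4}$. As $H\le e^{\kappa L}$, this proves (5.4) when $\kappa$ is small. ∎

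### 5.3. Proof of Proposition 5.1

Put
$$t=H^{-2b},\qquad\tau=H^{-3b},\qquad h=H^{-4b},\qquad\beta=h^{d+s+1}.$$
The constant $a$ was chosen so that $\beta t\tau e^{2\sigma}=1$. For $c\in\mathcal K$, apply Lemma 5.2 to the admissible matrix $S=T_c-I$, and set $V_1=tW+\tau U$.

**I. The resolvent of $V_1$.** Let $B_j$ be the ball of radius $h$ around $y_j$. These balls are disjoint; call their union $\mathcal B$. By (5.1), $V_1R_0$ has norm at most $H^{C-2b}\le\frac12$ on $L^2(B(\rho))$. So $V_1$ has no resonance in $|\zeta|\le1$, and on $\mathcal B\times\mathcal B$ the kernel of $R_{V_1}$ is $G(x-y,z)+\Phi(x,y)$, where
$$\Phi(x,y)=-\langle u_x,(I+V_1R_0)^{-1}V_1u_y\rangle=-\langle u_x,V_1u_y\rangle+\langle V_1u_x,R_0V_1u_y\rangle-\cdots .$$
Evaluate this at $(y_i,y_j)$ and multiply by $\beta$, noting that $\beta e^{2\sigma}=H^{5b}$. The contributions are as follows.

- The terms with coefficients $t$, $\tau$ and $t^2$ give $O(H^{3b-a})$, by (5.4).
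- The term with coefficient $t\tau$ gives $S_{ij}+O(H^{-2})$, by (5.5).
- The term with coefficient $\tau^2$, and all terms of order at least three, give $O(H^{C-b})$.

Moreover $|\nabla\Phi|\le e^{2\sigma}H^{C-2b}$, so $\beta\Phi$ varies by $O(H^{C-b})$ over $B_i\times B_j$. Here $C$ depends only on $d$. Choosing $b$ large, we obtain
$$\beta\Phi(x,y)=S_{ij}(\zeta)+O(H^{-2}),\qquad x\in B_i,\ y\in B_j.\tag{5.11}$$

In case (b), Lemma A.2 shows that $q_0$ has no resonance in $|\zeta|\le1$, and that $R_{q_0}-R_0$ is smaller than any fixed power of $H^{-1}$ on $L^2(B(2))$. On this space $\|R_0\|\le H^{Ca}$. By Lemma 2.1, in both cases $q_0+V_1$ has no resonance in $|\zeta|\le1$, and
$$\|R_{q_0+V_1}-R_{V_1}\|_{L^2(\mathcal B)\to L^2(\mathcal B)}\le H^{-2}.\tag{5.12}$$

**II. Reduction to a matrix.** Fix a real $\psi\in\mathcal C_c^\infty(B(1))$ with integral $1$, and put $\psi_j=h^{-d}\psi((\cdot-y_j)/h)$. We may assume $C_1\ge\sup|\psi|$. For $p$ as in (iii) and complex $|\theta|\le\frac14$, set
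$$p_1=\psi_1+\theta p,\qquad p_j=\psi_j\quad(j\ge2),\qquad V_2=\beta\sum_jp_j.$$
Define $\mathcal I:\mathbb C^N\to L^2(\mathcal B)$ and $\mathcal P:L^2(\mathcal B)\to\mathbb C^N$ by $\mathcal Ie_j=p_j$ and $(\mathcal Pf)_j=\int_{B_j}f$. Then $\mathcal{PI}=I+\theta e_1e_1^T$ and $\|\mathcal P\|\|\mathcal I\|=O(1)$.

The operator $V_2R_0$ has norm $O(h)$ on $L^2(\mathcal B)$. So (5.11) and (5.12) give
$$I+V_2R_{q_0+V_1}=I+E+\mathcal IS\mathcal P,\qquad\|E\|=O(NH^{-2}).$$
Factor out $I+E$ and apply Lemma 2.1. The resonances of $q_0+V_1+V_2$ in $|\zeta|\le1$ are, with multiplicities, the zeros of
$$\det\big(I+S\mathcal P(I+E)^{-1}\mathcal I\big)=\det\big(T_c+\theta(T_c-I)e_1e_1^T+X\big).$$
Here $\|X\|=O(NH^{-2})\le n^{-10}$. The matrix $X$ is holomorphic in $(\zeta,\theta)$ and continuous in $c$, and for $\theta=0$ it does not depend on $p$.

**III. Conclusion.** Choose $c$ by Lemma 3.1, and let $V=V_1+V_2$ with $\theta=0$. This potential is real and smooth, and its $\mathcal C^s$ norm is $O(H^{C-2b}+h)\le H^{-1}$. Property (i) is the conclusion of Lemma 3.1, and (iii) is Lemma 3.2(i).

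For (ii), take $p=\psi_1$. By Lemma 3.2(ii), $z$ is a resonance of $q+\theta\beta\psi_1$ for some $|\theta|<2|\zeta|^n$. By Lemma 2.1, $I+\theta\beta\psi_1R_q(z)$ is then not invertible on $L^2(B_1)$. Since $|\beta\psi_1|\le1$, this forces $|\theta|\,\|R_q(z)\|\ge1$. ∎

## 6. Proofs of the Lower Bounds

Replacing $q(x)$ by $\mu^2q(\mu(x-x_0))$ multiplies the resonances by $\mu$ and the norm of the resolvent by $\mu^{-2}$. With a fixed $\mu\ge1$, we can therefore move Proposition 5.1 from $B(2)$ into any given ball in $Q$.

*Proof of Theorem 1.4.* Use case (a) with $L=r/(2\mu)$. Then $n\ge c(r/\log r)^d$ and $H^{-1}\le e^{-cr}$. The pole has order at least $n$ by Proposition 5.1(ii). ∎

*Proof of the lower bound in Theorem 1.3.* Take the same potential $q$. We work in the coordinates of Proposition 5.1, where the required accuracy is $\varepsilon/\mu\le\varepsilon$. Suppose that a correct algorithm reads at most $P\ge1$ values of $q$.

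Divide a cube of edge length $h/d$ inside $B_1$ into $j^d$ equal cubes, where $j=\lceil(2P)^{1/d}\rceil$. At least half of them contain no sample point in their interior. Place a rescaled copy of a fixed nonnegative bump function inside each of these, and normalize the sum $p$ to have integral $1$. Then
$$|p|\le C_1h^{-d},\qquad\|p\|_{\mathcal C^s}\le Ch^{-d-s}j^s,$$
with $C_1$ depending only on $d$.

Put $\theta=\frac14j^{-s}$ and $\tilde q=q+\theta h^{d+s+1}p$. This potential is real and smooth, and $\|\tilde q-q\|_{\mathcal C^s}\le Ch$. So after rescaling it belongs to $\Omega$ when $r$ is large. It agrees with $q$ at all sample points, so the algorithm returns the same list for both.

This list contains a point within $\varepsilon$ of $z_0$, and that point is within $\varepsilon$ of a resonance of $\tilde q$. By Proposition 5.1(iii),
$$(2\varepsilon)^n>\theta/2\ge cP^{-s/d}.$$
Hence $\log P\ge\frac{d}{s}\,n\log\frac1{2\varepsilon}-C$. Since $\varepsilon\le\frac14$ and $n\ge c(r/\log r)^d$, the lower bound follows. ∎

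*Proof of Theorem 1.5.* Let $\mathcal O_j$ be the set of $q\in\mathcal X$ for which there is a point $z$ with
$$|z|>j,\qquad\operatorname{dist}(z,\operatorname{Res}(q))>\tfrac14,\qquad\|R_q(z)\|>\exp(|z|^{d-1/j}).$$
This set is open, because $K_q(z)$ depends continuously on $q$, locally uniformly in $z$. By Baire's theorem it suffices to prove that it is dense.

Fix $0<\delta<1/(jd)$. Any element of $\mathcal X$ can be approximated in $\mathcal X$ by a real $q_0$ of Gevrey order $1+\delta/4$ supported in the interior of $Q$: shrink the support slightly and mollify with a Gevrey kernel. This $q_0$ vanishes on some ball in $Q$.

Apply case (b) of Proposition 5.1 in that ball, with $s$ as large as we like. As $L\to\infty$, the resulting potentials $q$ tend to $q_0$ in $\mathcal C^s$. At $z=\mu(z_0+\frac12)$ the distance to the resonances is at least $\frac12$, and
$$\|R_q(z)\|\ge\mu^{-2}2^{n-1},\qquad n=\lfloor L^{1-\delta}\rfloor^d .$$
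Since $|z|=O(L)$ and $d\delta<1/j$, we have $q\in\mathcal O_j$ for large $L$. ∎

## Appendix A. Fundamental Solutions

**Lemma A.1.** *For each $l\ge0$ there is an entire function $\eta_l$ such that*
$$Y(\partial_x)G(x-y,z)\big|_{x=0}=\eta_l(z)Y(y),\qquad|y|=1,$$
*for all harmonic polynomials $Y$ that are homogeneous of degree $l$. If $|\operatorname{Re}z|\ge4l+2d$, then $|\eta_l(z)|\ge c_de^{-\operatorname{Im}z}$, where $c_d>0$ depends only on $d$.*

*Proof.* Hobson's formula $Y(\partial)f(|x|)=Y(x)(r^{-1}\partial_r)^lf$, where $r=|x|$, gives the identity with $\eta_l=(-r^{-1}\partial_r)^lG|_{r=1}$. Also $G=c_d(-r^{-1}\partial_r)^{(d-3)/2}(e^{\mathrm izr}/r)$. Hence $\eta_l=c_de^{\mathrm iz}\vartheta_j(-\mathrm iz)$, where $j=l+\frac{d-3}2$ and $\vartheta_j$ is the monic reverse Bessel polynomial of degree $j$. It suffices to show that $\vartheta_j(x)\ne0$ for $|\operatorname{Im}x|\ge4(j+1)$, since then every linear factor of $\vartheta_j(-\mathrm iz)$ has modulus at least $1$.

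The function $w=e^{-x}x^{-j}\vartheta_j(x)$ solves $w''=(1+j(j+1)x^{-2})w$. So $f=-w'/w-1$ satisfies
$$f'=2f+f^2-j(j+1)x^{-2}.$$
On a horizontal line with $|\operatorname{Im}x|\ge4(j+1)$, the last term has modulus at most $\frac1{16}$, and $f\to0$ as $\operatorname{Re}x\to+\infty$. Wherever $|f|=\frac12$, the equation shows that $|f|^2$ is strictly increasing in $\operatorname{Re}x$. So $|f|$ cannot reach $\frac12$ as we move to the left, and $w$ has no zero on the line. ∎

The next lemma says that a Gevrey potential reflects almost nothing at high frequency. The proof is Hadamard's parametrix construction [18, §17.4], with control of the constants.

**Lemma A.2.** *Let $q_0$, $\delta$, $k$ and $H$ be as in case (b) of Section 5, and fix $a,a'>0$. If $L$ is large and $|z-L|\le a\log H+1$, then $z$ is not a resonance of $q_0$, and*
$$\|R_{q_0}(z)-R_0(z)\|_{L^2(B(2))\to L^2(B(2))}\le H^{-a'}.$$

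*Proof.* Let $\gamma=1+\delta/4$, and let $J$ be a large fixed multiple of $k$. Constants may depend on $q_0,a,\delta$, but not on $J/k$. Put $\Lambda=C_0J^\gamma$ and
$$\|f\|_m=\max_{|\alpha|\le m}\Lambda^{-|\alpha|}\sup|\partial^\alpha f|,\qquad m\le4J.$$
Let $C_0$ be large. By Leibniz's rule, multiplication by a fixed Gevrey function of order $\gamma$ is then bounded in these norms, uniformly in $m$ and $J$. Also $\|\partial_if\|_{m-1}\le\Lambda\|f\|_m$. For large $L$, both $C\Lambda^2/(JL)$ and $C\Lambda/L$ are at most $L^{-\delta/3}$.

Let $F_j=(\partial/\partial(z^2))^jG$. For $j\ge1$,
$$(-\Delta-z^2)F_j=jF_{j-1},\qquad2\nabla F_j=-xF_{j-1}.$$
This is seen on the Fourier side for $\operatorname{Im}z>0$, and follows in general by continuation. Cauchy's estimate in $z^2$, on a circle of radius $jL$, gives $|F_j|\le H^C(C/L)^j|x|^{2-d}$ for bounded $x$. Away from $x=0$, the same bound holds for $e^{-\mathrm iL|x|}F_j$ in a fixed complex neighborhood.

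Define $U_0=1$ and
$$U_j(x,y)=\int_0^1t^{j-1}\big[(\Delta_x-q_0)U_{j-1}\big](y+t(x-y),y)\,dt .$$
By induction, $\|U_j(\cdot,y)\|_{4J-2j}\le(C\Lambda^2)^j/j!$ for $j\le J$. Moreover $U_j=0$ on $B(2)\times B(2)$ for $j\ge1$, because $B(2)$ is convex and $q_0$ vanishes there.

Since $(j+(x-y)\cdot\nabla_x)U_j=(\Delta_x-q_0)U_{j-1}$, the kernel $\mathcal E=\sum_{j\le J}U_j(x,y)F_j(x-y)$ satisfies
$$(-\Delta_x+q_0-z^2)\mathcal E=\delta_y+\mathcal R,\qquad\mathcal R=F_J\,(q_0-\Delta_x)U_J .$$
Here $\delta_y$ is the point mass at $y$. On bounded sets, $|\mathcal R|\le H^CL^{-\delta J/3}|x-y|^{2-d}$. Because $\sum_j(C\Lambda^2/L)^j/j!\le e^J\le H$, we also have $|\mathcal E|\le H^C|x-y|^{2-d}$.

Let $B=B(r_1)$ contain $B(2)$ and $\operatorname{supp}q_0$, and let $\chi$ be a Gevrey cutoff of order $\gamma$ equal to $1$ on $B(10r_1)$. Apply (2.2) to $\chi(\mathcal E-G)$. As operators on $L^2(B)$, we get
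$$\mathcal E=R_0(I-q_0\mathcal E)+\mathcal Z,\qquad\mathcal Z=R_0\chi\mathcal R+R_0[-\Delta,\chi](\mathcal E-G).$$
The kernel of the last term is an integral over $x'\in\operatorname{supp}\nabla\chi$ with oscillating factor $e^{\mathrm iL(|x-x'|+|x'-y|)}$. For $x,y\in B$, the function $|x-x'|+|x'-y|$ is analytic in $x'$ there, and its gradient has length at least $1$. The amplitude has norm at most $H^C$ in $\|\cdot\|_J$. Each of $J$ integrations by parts gains a factor $C\Lambda/L$. Altogether, $\|\mathcal Z\|\le H^CL^{-\delta J/3}$.

It follows that $(I+K_{q_0})(I-q_0\mathcal E)=I-q_0\mathcal Z$ is invertible when $J/k$ is large. Since $I+K_{q_0}$ has index zero, it is invertible too, and
$$R_{q_0}=(\mathcal E-\mathcal Z)(I-q_0\mathcal Z)^{-1}=\mathcal E+O(H^CL^{-\delta J/3}).$$
Finally, $\mathcal E=G$ on $B(2)\times B(2)$. Taking $J/k$ large completes the proof. ∎
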